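\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\m}{\mathfrak m}
\newcommand{\bary}{\mathrm{bar}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Invariant Hermite-Einstein metrics]{A barycenter criterion for invariant Hermite-Einstein almost-K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a compact connected Lie group act in a Hamiltonian way on a compact monotone symplectic manifold, with cohomogeneity at least two and with a moment polytope which is not a point. We give a necessary and sufficient condition for the existence of an invariant Hermite-Einstein almost-K\"ahler metric. It consists of finitely many linear conditions on the Duistermaat--Heckman barycenter of the polytope. For a torus, it is the vanishing of the Futaki invariant. For a non-abelian group, it contains further obstructions.
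\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a compact connected symplectic manifold of dimension $2n$. Each compatible almost-complex structure $J$ gives an almost-K\"ahler metric $g=\omega(\cdot,J\cdot)$, a Hermitian Ricci form $\rho_J\in 2\pi c_1(M)$ and a Hermitian scalar curvature $s_J$, with $s_J\,\omega^n=2n\,\rho_J\wedge\omega^{n-1}$. Following Lejmi \cite{lej}, the metric is \emph{Hermite-Einstein} (HEAK) when $\rho_J$ is a constant multiple of $\omega$.

By Fujiki and Donaldson \cite{fuj,don}, $s_J$ is a moment map for the Hamiltonian group, so the existence of such metrics should be governed by a stability condition. The known obstructions come from symmetries. For a compact group $G$ acting in a Hamiltonian way, let $AK^G_\omega$ be the space of $G$-invariant compatible structures. If it contains a HEAK metric, then the symplectic Futaki invariant of $G$ vanishes \cite{lej}.

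In K\"ahler geometry, explicit existence criteria are available when the group is very large. Wang--Zhu \cite{wan-zhu} proved that a toric Fano manifold is K\"ahler-Einstein exactly when the barycenter of its polytope is the origin. Delcroix \cite{del1,del2} found the barycenter criterion for group compactifications and for spherical Fano manifolds. With less symmetry, the Futaki invariant does not decide the question \cite{tia}.

In the almost-K\"ahler case, the literature is mostly concerned with homogeneous spaces \cite{ale-pod,ved}, toric manifolds and projective bundles \cite{don2,leg,jub}, and deformations. In \cite{lej2}, Lejmi deforms $4$-dimensional HEAK metrics to metrics of constant Hermitian scalar curvature. In the positive case he imposes invariance under a maximal torus and has to stay near an integrable structure, where existence is known from K\"ahler geometry. Keller--Lejmi \cite{kel-lej} suggested that there should be a notion of stability for $AK^G_\omega$.

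In this paper we determine when $AK_\omega^G$ contains a HEAK metric, without assuming that $M$ is K\"ahler or that $G$ is large. A non-trivial Hamiltonian symmetry forces the Einstein constant to be positive \cite{lej}, so we may suppose that $[\omega]=2\pi c_1(M)$.

Let $G$ be connected and identify $\g$ with $\g^*$ by an invariant inner product. The moment map $\mu:M\to\g$ has a canonical normalization, see \eqref{norm}. Let $\varphi(m)$ be the point of the closed Weyl chamber $\mathfrak t_+$ conjugate to $\mu(m)$, and put
\[
P=\varphi(M),\qquad \bary=\int_M\varphi\,\omega^n\Big/\int_M\omega^n .
\]
Let $\sigma$ be the open face of $\mathfrak t_+$ containing the relative interior $P^\circ$ of the polytope $P$. Let $L$ be the centralizer of $\sigma$ and $K$ the kernel of the action of $L$ on $\mu^{-1}(\sigma)$. Then $K$ is a principal isotropy group, and $\mathbb A=L/K$ is a torus with Lie algebra $\fa=\mathfrak l\cap\mathfrak k^\perp$. Let $R$ be the set of roots which are positive on $\sigma$, and put
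\[
\kappa=\sum_{\alpha\in R}\alpha,\qquad \mathfrak n=\bigoplus_{\alpha\in R}\g^{\mathbb C}_\alpha .
\]
Finally, let $\Sigma\subset\fa$ be the set of weights of $\mathbb A$ on the space $(S^2\mathfrak n)^K$ of $K$-invariants. Denote by $\mathcal C$ the convex cone generated by $\Sigma$ and by $\mathcal V\subset\fa$ its dual cone.

\begin{theorem}\label{main}
Let $[\omega]=2\pi c_1(M)$ and let the compact connected Lie group $G$ act on $(M,\omega)$ in a Hamiltonian way. Suppose that $\dim M/G\geq2$ and that $P$ is not a point. Then the following are equivalent.
\begin{enumerate}
\item[(i)] $AK^G_\omega$ contains a HEAK metric.
\item[(ii)] $AK^G_\omega$ contains a metric of constant Hermitian scalar curvature.
\item[(iii)] $\langle\bary-\kappa,Y\rangle\geq0$ for all $Y\in\mathcal V$, with equality only if the function $\langle Y,\varphi\rangle$ is smooth on $M$.
\end{enumerate}
\end{theorem}

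Condition (iii) has the form of K-polystability, the smooth functions playing the role of product test configurations. When $K$ is trivial, $\mathcal C$ is the cone of positive roots. For a group compactification, it is the cone of Delcroix's criterion \cite{del1}. When $G$ is a torus, $\kappa=0$ and $\mathcal V=\fa$, and $\bary$ is a multiple of the Futaki invariant. So the criterion of Wang--Zhu holds for tori of any dimension.

\begin{corollary}
Let a non-trivial torus act effectively and in a Hamiltonian way on $(M,\omega)$, where $[\omega]=2\pi c_1(M)$ and $2n\geq4$. There is an invariant HEAK metric if and only if the Futaki invariant of the torus vanishes.
\end{corollary}

Theorem \ref{main} follows from a result on prescribing the Hermitian Ricci form, Theorem \ref{calabi}, in which $M$ need not be monotone. The idea is to prescribe the connection on the canonical bundle. Its component along $\fa$ carries all the obstructions, and we find them by convex duality. The other components are adjusted by rapid oscillations of $J$.

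The first step develops Donaldson's observation \cite{don2} that the toric almost-K\"ahler equation is linear; for a torus it amounts to finding a positive Stein kernel, compare \cite{fat}. The second adapts the spirals of Nash \cite{nas} and convex integration \cite{gro}. Small errors are removed by an underdetermined elliptic argument in the manner of Fischer--Marsden \cite{fis-mar}.

\section{Preliminaries}

Integrals and divergences refer to $\omega^n/n!$. We write $\Delta_J=-\dv\grad$. The Hamiltonian field $X_f$ is defined by $\omega(X_f,\cdot)=-df$, so that $X_f=J\grad f$. The generator $\xi_M$ of $\xi\in\g$ has Hamiltonian $\mu_\xi=\langle\mu,\xi\rangle$. Invariant means $G$-invariant. We assume throughout that $\dim M/G\geq2$ and $r=\dim P\geq1$.

\subsection{The canonical bundle}
Let $\Omega$ be a local unit $(n,0)$-form. The Hermitian connection is $\nabla\Omega=\sqrt{-1}\,\theta\otimes\Omega$, where the real $1$-form $\theta$ is determined by
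\begin{equation}\label{theta}
(d\Omega)^{n,1}=\sqrt{-1}\,\theta\wedge\Omega ,
\end{equation}
and $\rho_J=d\theta$. Write $(\mathfrak L_X\Omega)^{n,0}=(\frac12\dv X+\sqrt{-1}\,\ell(X))\Omega$. Contracting \eqref{theta} with $X+\sqrt{-1}JX$ gives
\begin{equation}\label{ell}
\theta(X)=\ell(X)+\tfrac12\dv(JX).
\end{equation}

Fix $J\in AK^G_\omega$. For an invariant symmetric endomorphism $A$ anticommuting with $J$, put $J_A=e^{-A/2}Je^{A/2}$. The map $e^{A/2}$ identifies the canonical bundles. The two connections then differ by an invariant $1$-form $\Gamma(A)$, which is a smooth function of $(A,\nabla A)$, affine in $\nabla A$. We have $\rho_{J_A}=\rho_J+d\Gamma(A)$. By Mohsen's formula (see \cite{lej}), the linearization $\mathcal D$ of $\Gamma$ at $0$ has symbol $A\mapsto\frac12\zeta\circ JA$. This is onto for each covector $\zeta\ne0$, so $\mathcal D\mathcal D^*$ is elliptic.

For an invariant $1$-form $\beta$, define $\hat\beta:M\to\g$ by $\langle\hat\beta,\xi\rangle=\beta(\xi_M)$. We have $\rho_J(\xi_M,\cdot)=-\frac12d\Delta_J\mu_\xi$ by \cite{lej}. At a zero of $\xi_M$, the value of $\Delta_J\mu_\xi$ depends only on the weights of $\xi$. Hence, by Cartan's formula,
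\begin{equation}\label{vert}
\rho_{J'}=\rho_J+d\beta\quad\Longrightarrow\quad \Delta_{J'}\mu=\Delta_J\mu+2\hat\beta .
\end{equation}
In the same way, if $\omega=\rho_J+d\beta$ with $\beta$ invariant, we can add a central constant to $\mu$ so that
\begin{equation}\label{norm}
2\mu=\Delta_J\mu+2\hat\beta .
\end{equation}
This normalization does not depend on $J$ or $\beta$.

\subsection{The principal cross-section}
We use the following facts \cite{kir,lmtw,sja}.
\begin{enumerate}
\item[(a)] $P$ is a convex polytope, the fibers of $\mu$ are connected, and $\varphi:M\to P$ is open.
\item[(b)] $N=\mu^{-1}(\sigma)$ is a connected symplectic submanifold on which $[L,L]$ acts trivially, and $G\cdot N=G\times_LN$ is open and dense.
\item[(c)] If $\mu(m)=x$, a neighborhood of $G\cdot m$ is modeled on $G\times_{G_m}((\g_x\cap\g_m^\perp)\times V)$, where $V$ is a symplectic representation of $G_m$. There $\mu[1,y,z]=x+y+\mu_V(z)$, with $\mu_V:V\to\g_m$ the quadratic moment map.
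\end{enumerate}
Let $N^\circ\subset N$ be the set where $\mathbb A$ acts freely, and put $M^\circ=G\cdot N^\circ$. The affine span of $P$ is parallel to $\fa$. We write $\varphi_1,\dots,\varphi_r$ for the components of $\varphi$ in an orthonormal basis of $\fa$.

The set $M\setminus M^\circ$ is a countable union of submanifolds of codimension at least two. This is clear for $N\setminus N^\circ$, and for the points where $\g_m$ acts non-trivially on the slice. At the remaining points, $\g_x\cap\g_m^\perp$ is an ideal of $\g_x$, whose singular elements have codimension three.

The submersion $\varphi:N^\circ\to P^\circ$ is onto. Indeed, near a point of $N$ over $x\in P^\circ$ we have $\varphi=x+y+\sum|z_j|^2w_j$, and by openness a combination of the weights $w_j$ with positive coefficients vanishes. The fiber of $N^\circ$ over a regular value of $\varphi|_N$ is connected, because it is the complement of a set of codimension two in a connected manifold.

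Along $N$ we have an $\omega$-orthogonal splitting $TM=TN\oplus\m$, where $\m=\mathfrak l^\perp=\bigoplus_{\alpha\in R}\m_\alpha$. Fix an invariant compatible structure $J_*$ on $M^\circ$ which preserves this splitting and is the standard structure of the coadjoint orbit on $\m$. Its metric on $\m$ is $g_*=\sum\langle\alpha,\mu\rangle|\zeta_\alpha|^2$.

Let $Y\in\fa$. The function $\langle Y,\varphi\rangle-\mu_Y$ takes the value $\frac12\langle[\zeta,Y],[\zeta,\mu(m)]\rangle+O(|\zeta|^3)$ at $e^\zeta m$, for $\zeta\in\m$ and $m\in N$. So along $N^\circ$, for any metric,
\begin{equation}\label{hess}
\mathrm{Hess}\langle Y,\varphi\rangle=\mathrm{Hess}\,\mu_Y+Q_Y,\qquad Q_Y=\sum_{\alpha\in R}\langle\alpha,Y\rangle\,g_*|_{\m_\alpha}.
\end{equation}
Define an invariant function $\Phi_J:M^\circ\to\fa$ by $\tr_gQ_Y=\langle2\kappa+\Phi_J,Y\rangle$. With $\pi$ the orthogonal projection onto $\fa$, we define two further invariant functions by their values on $N^\circ$:
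\begin{equation}\label{F}
F_J=\Delta_J\varphi+\Phi_J=\pi(\Delta_J\mu-2\kappa),\qquad F(\beta)=2\pi\hat\beta .
\end{equation}
Both are bounded. By \eqref{vert}, $\rho_{J'}=\rho_J+d\beta$ implies $F_{J'}=F_J+F(\beta)$. We also put $H_J=(g(d\varphi_i,d\varphi_j))$.

At $m\in N^\circ$, write the cometric of a $K$-invariant compatible structure $J$ as $g^{-1}=e^{2S}g_*^{-1}$, and put $W=\sinh S$. Then $W$ is a global coordinate on the space of these structures. It ranges over the $K$-invariant symmetric $J_*$-antilinear endomorphisms, that is, over $S^2(T_mN\oplus\mathfrak n)^K$. Let $W=\sum W_\gamma$ be the weight decomposition for $\mathbb A$, where $T_mN$ is given weight zero.

\begin{lemma}\label{linalg}
We have $\Phi_J=\sum|W_\gamma|^2\gamma\in\mathcal C$. Moreover, $Q_Y\geq-C|Y|\,g$ for all $Y\in\mathcal V$, where $C$ does not depend on $m$ or $J$.
\end{lemma}

\begin{proof}
Write $Q_Y=g_*(\tilde Y\cdot,\cdot)$. The complex linear part of $e^{2S}$ is $1+2W^2$. So
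\[
\tr_gQ_Y=\tr\tilde Y+\tr W(\tilde YW+W\tilde Y),
\]
which is the formula. A non-zero weight $\gamma\notin\Sigma$ occurs in $\mathfrak n^K$, and then $2\gamma\in\Sigma$. Hence $\Phi_J\in\mathcal C$.

Split $(T_mM,J_*)$ orthogonally into irreducible complex $K$-modules $T_j$ on which $\tilde Y$ is a scalar $y_j$. Since $Y\in\mathcal V$, we have $y_j\geq0$ if $T_j$ is of real type, and $y_j+y_k\geq0$ if $T_k\cong\overline T_j$ with $k\neq j$. It suffices to treat one real isotypic component, in which the least $y_j$ is $y_1=-c<0$. On it $Q_Y\geq c\,\omega(\cdot,I\cdot)$, where $I$ is as follows.

If $T_1$ is of complex type, take $I=-J_*$ on the copies of $T_1$ and $I=J_*$ on those of $\overline T_1$. Then $I$ commutes with all $K$-equivariant maps, in particular with $J$. So it is $g$-orthogonal, and $Q_Y\geq-cg$.

If $T_1$ is quaternionic, take $I=-J_*$ on $T_1$ and $I=J_*$ on the other summands. The map $-JI$, which represents $\omega(\cdot,I\cdot)$ with respect to $g$, is symmetric and symplectic. Its spectrum is therefore stable under inversion. Its negative part is an irreducible real $K$-module, so its only negative eigenvalue is $-1$. Again $Q_Y\geq-cg$.
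\end{proof}

We call $J\in AK^G_\omega$ \emph{regular} if, at some $m\in N^\circ$, the pointwise map $\Phi$ is a submersion to the span of $\mathcal C$ at $J(m)$. This holds if $W_\gamma(m)\neq0$ for all $\gamma\in\Sigma$, which can be arranged by a change near one orbit.

\begin{lemma}\label{flux}
Let $Z_1,\dots,Z_r$ be invariant vector fields on $M^\circ$ such that $H'=(d\varphi_j(Z_i))$ is symmetric and positive definite. Given $J$, there is an invariant compatible $J'$ on $M^\circ$ with $\Phi_{J'}=\Phi_J$ and $\Delta_{J'}\varphi_i=-\dv Z_i$. It depends smoothly and pointwise on $(J,Z)$, and it equals $J$ where $Z=\grad\varphi$. If $J$ is regular, so is $J'$.
\end{lemma}

\begin{proof}
Split $TN=\fa\oplus J_*\fa\oplus E$ orthogonally for $g_*$, and identify $J_*\fa$ with $\mathbb R^r$ by $d\varphi$. First conjugate $J$ by the symplectic map which is $H'^{1/2}H_J^{-1/2}$ on $J_*\fa$, its inverse transpose on $\fa$, and the identity on $E\oplus\m$. This changes $H_J$ to $H'$.

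Next conjugate by $\exp\sum(w_i\otimes d\varphi_i-X_{\varphi_i}\otimes\omega(w_i,\cdot))$, where $w_i\in E$. This adds $\sum_iH'_{ij}w_i$ to $\grad\varphi_j$ modulo $\fa$. So there is a unique choice of the $w_i$ for which $\grad\varphi_j-Z_j$ becomes tangent to the orbits. Invariant fields tangent to the orbits have zero divergence. Both conjugations preserve each $Q_Y$, and hence the pointwise map $\Phi$.
\end{proof}

\section{Monotone fields on the moment polytope}

A map $Y:P^\circ\to\fa$ is \emph{monotone} if $\langle Y(x)-Y(x'),x-x'\rangle\geq0$ for all $x,x'$. Such a map is locally bounded. Up to null sets, the monotone maps are the locally integrable maps whose symmetrized derivative $\partial Y$ is a positive semidefinite measure. Pulling back by the submersion $\varphi$, we get a positive measure $H_J\cdot\partial Y$ on $M^\circ$. We write $Y$ also for $Y\circ\varphi$, and put $X_Y=\sum Y_iX_{\varphi_i}$. Then
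\[
2\beta(X_Y)=\langle F(\beta),Y\rangle .
\]
We call $Y$ \emph{admissible} if it is monotone, takes values in $\mathcal V$, and is integrable on $M$. We call it \emph{trivial} if $\partial Y=0$ and it takes values in $\mathcal C^\perp$. Fields with $\partial Y=0$ are affine. We denote by $\|Y\|$ the distance in $L^1(M)$ from $Y$ to the trivial fields.

Let $\mathcal Z$ be the space of $r$-tuples $Z$ of invariant vector fields with compact support in $M^\circ$ for which $d\varphi(Z)=(d\varphi_j(Z_i))$ is symmetric.

\begin{lemma}\label{dual}
Let $u:M^\circ\to\fa$ be invariant and locally integrable. Suppose that $\int\langle u,\dv Z\rangle\leq0$ for all $Z\in\mathcal Z$ with $d\varphi(Z)\geq0$. Then $u=Y\circ\varphi$ almost everywhere, with $Y$ monotone.
\end{lemma}

\begin{proof}
Taking $d\varphi(Z)=0$ shows that $u$ is locally constant along the fibers of $\varphi:N^\circ\to P^\circ$. These are connected over an open set of full measure, so $u=Y\circ\varphi$. Then $\int d\varphi(Z)\cdot\partial Y\geq0$. Here $d\varphi(Z)$ can be any invariant non-negative matrix function with compact support, so $\partial Y\geq0$.
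\end{proof}

The next two lemmas control what happens near $M\setminus M^\circ$, where $\varphi$ is singular.

\begin{lemma}\label{parts}
If $Y$ is admissible and $J\in AK^G_\omega$, then
\[
\int_M\langle F_J,Y\rangle=\int_{M^\circ}H_J\cdot\partial Y+\int_{M^\circ}\langle\Phi_J,Y\rangle .
\]
In particular, the left side vanishes when $Y$ is trivial.
\end{lemma}

\begin{proof}
The $1$-form $\eta=\sum Y_id\varphi_i$ is integrable, since $\varphi$ is Lipschitz. By \eqref{hess} and Lemma \ref{linalg}, its symmetrized covariant derivative on $M^\circ$ is a measure bounded below by $-C|Y|g$. Its trace is $H_J\cdot\partial Y+\langle\Phi_J-F_J,Y\rangle$. So it is enough to show that this measure, extended by zero, is the symmetrized derivative of $\eta$ on $M$. We use slicing, as for functions of bounded deformation \cite{acd}.

In a chart, let $e$ be a constant vector and let $\varsigma$ be the measure $\partial_e(\eta(e))$ on $M^\circ$. It is bounded below by an integrable function. Fix a compact subset of the chart. The lines parallel to $e$ which meet it in a point of $M\setminus M^\circ$ form a closed null set $\Xi$. Take smooth functions $\chi_k$, constant on these parallel lines and vanishing near $\Xi$, which increase to $1$ off $\Xi$. For a test function $\psi\geq0$ supported in the compact set,
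\[
\int\psi\chi_k\,d\varsigma=-\int\chi_k\,\eta(e)\,\partial_e\psi\longrightarrow-\int\eta(e)\,\partial_e\psi .
\]
Taking $\psi$ supported in $M^\circ$ shows that $\varsigma$ gives no mass to $\Xi$. For general $\psi$, monotone convergence then shows that $\varsigma$ is finite and equals $\partial_e(\eta(e))$. We conclude by polarizing in $e$.
\end{proof}

\begin{lemma}\label{integrable}
If $Y$ is monotone and $\int_{M^\circ}H_J\cdot\partial Y<\infty$, then $Y\in L^1(M)$.
\end{lemma}

\begin{proof}
Write $H=H_J$. We prove the following claim. For each $m\in M$ and each invariant neighborhood $U'$ of $m$, there are a neighborhood $U$, a compact set $B\subset P^\circ$ and a constant $C$ such that every monotone $Y$ satisfies
\begin{equation}\label{claim}
\int_U|Y|\leq C\int_{U'\cap M^\circ}H\cdot\partial Y+C\sup_B|Y| .
\end{equation}
This is obvious if $x=\varphi(m)$ lies in $P^\circ$. For $x\in\partial P$ we use induction on $\dim G_m+\dim G_{\mu(m)}$.

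We may assume $\mu(m)=x$, and we work on the slice of the model (c). For invariant functions, integrals are comparable to Lebesgue integrals on the slice, and $H$ is comparable to its Euclidean counterpart. Write $y=y_0+y'$ and $z=z_0+z'$, where $y_0$ is the projection to the subspace of elements central in $\g_x$, and $z_0$ is the projection to $V^{\g_m}$. Put $p'=(y',z')$ and $[p']=|y'|+|z'|^2$.

At a point near $m$ with $p'\neq0$, either the isotropy algebra or the centralizer of $\mu$ is smaller. So the claim holds there. Points with $p'=0$ map to $\partial P$, because $x\pm y_0\in P$. In particular $k=\dim y'+\frac12\dim z'$ is positive.

For small $t>0$ and small $c$ in the $y_0$-space, put
\[
\tau(y_0,z_0,y',z')=(c+ty_0,z_0,ty',\sqrt t\,z'),\qquad Y_{c,t}(x+v)=Y(x+c+tv).
\]
Then $\varphi\circ\tau-x=c+t(\varphi-x)$, and $Y_{c,t}$ is a monotone field on $P^\circ$. Differentiating this identity gives $tH\leq C\,H\circ\tau$. Hence
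\[
H\cdot\partial Y_{c,t}\leq C\,(H\cdot\partial Y)\circ\tau .
\]
Denote by $\iint$ integration against $t^{k-1}dc\,dt$ over $|c|<\epsilon$, $0<t<\epsilon$. If $S$ is a compact subset of $\{p'\neq0\}$ and $\psi\geq0$, a change of variables gives $\iint\int_S\psi\circ\tau\leq C\int_{U'}\psi$. Therefore
\begin{equation}\label{shell}
\iint\int_SH\cdot\partial Y_{c,t}\leq C\int_{U'\cap M^\circ}H\cdot\partial Y .
\end{equation}
For the shell $S_0=\{|y_0|,|z_0|\leq\epsilon_0,\ \epsilon_0/2\leq[p']\leq\epsilon_0\}$ we also have $\int_U\psi\leq C\iint\int_{S_0}\psi\circ\tau$ for a small enough $U$.

Cover $S_0$ by finitely many neighborhoods where the claim holds, and apply it to $Y_{c,t}$. By \eqref{shell}, it remains to bound $\iint\sup_B|Y_{c,t}|$ by the right side of \eqref{claim}, for a given compact $B\subset P^\circ$. We are still free to decrease $\epsilon$.

There are $c_0>0$ and a compact $B_1\subset P^\circ$ such that
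\begin{equation}\label{inward}
c_0|Y(x_1)|\leq-\langle Y(x_1),v\rangle+C\sup_{B_1}|Y|
\end{equation}
whenever $x_1\in P^\circ$ is near $x$ and $x+v$ is near $B$. To see this, use monotonicity between $x_1$ and $x_1+v+c_0Y(x_1)/|Y(x_1)|$.

Choose a smooth probability density $\chi$ on the slice, supported in $M^\circ$ and close to $m$. Put $e(p)=\varphi(p)-x$. For $x+v\in B$, monotonicity gives
\[
-\langle Y_{c,t}(x+v),v-e\rangle\leq C|Y_{c,t}(x+e)| .
\]
Apply \eqref{inward} first for $B$ and then for $\varphi(\mathrm{supp}\,\chi)$. After enlarging $B_1$, we get
\[
\sup_B|Y_{c,t}|\leq C\,a(c,t)+C'\sup_{B_1}|Y|,\qquad a(c,t)=-\int\chi\,\langle Y_{c,t}(x+e),e\rangle\,dp .
\]
The values $a(c,\epsilon)$ are bounded by the supremum of $|Y|$ on a compact subset of $P^\circ$, up to a constant. Since $H$ is positive definite on $\mathrm{supp}\,\chi$,
\[
0\leq-t\,\partial_ta=\int\chi\,\partial Y_{c,t}(e,e)\leq C\int\chi\,H\cdot\partial Y_{c,t}.
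\]
Finally $k\int_0^\epsilon t^{k-1}a\,dt=\epsilon^ka(c,\epsilon)-\int_0^\epsilon t^k\partial_ta\,dt$, so \eqref{shell} completes the proof.
\end{proof}

We will also need a Korn inequality.

\begin{lemma}\label{korn}
For each monotone $Y\in L^1(M)$ there is a field $Y_0$ with $\partial Y_0=0$ and $\int|Y-Y_0|\leq C\int\langle\varphi-\bary,Y\rangle$.
\end{lemma}

\begin{proof}
Let $\varpi$ be the push-forward of the volume to $P$, and put $q(x,x')=\langle Y(x)-Y(x'),x-x'\rangle\geq0$. The right side is a constant multiple of $\bar q=\int q\,d\varpi\,d\varpi$.

Fix small balls around the vertices of an $r$-simplex in $P^\circ$. By averaging, they contain points $x_0,\dots,x_r$ with $q(x_i,x_j)\leq C\bar q$ and $\int q(\cdot,x_i)\,d\varpi\leq C\bar q$. The numbers $q(x_i,x_j)$ determine the symmetrized derivative of the affine field which interpolates $Y$ at these points. So after subtracting a suitable $Y_0$, which does not change $q$, we have $|Y(x_i)|\leq C\bar q$.

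Then $\int|\langle Y(x),x-x_i\rangle|\,d\varpi\leq C\bar q$. Taking differences bounds $\langle Y,x_i-x_0\rangle$ in $L^1$ for each $i$.
\end{proof}

\section{Prescribing the Hermitian Ricci form}

\begin{theorem}\label{calabi}
Let $J\in AK^G_\omega$ and let $\beta$ be an invariant $1$-form. Suppose that, for some $\delta_0>0$ and all admissible $Y$,
\begin{equation}\label{stable}
\int_M\langle F_J+F(\beta),Y\rangle\geq\delta_0\|Y\| .
\end{equation}
Then $\rho_J+d\beta$ is the Hermitian Ricci form of an element of $AK^G_\omega$.
\end{theorem}

The function $F_J+F(\beta)$ depends only on $\rho_J+d\beta$, so we may assume that $J$ is regular. The theorem then follows from Propositions \ref{first} and \ref{second} below, applied in turn.

\subsection{Removing small errors}
Fix $p>2n$. Choose $\xi\in\fa\setminus\{0\}$ such that $\mathrm{ad}\,\xi$ is invertible on $\m^K$. This is possible because the weights of $\mathbb A$ on $\mathfrak n^K$ are non-zero. Put $f=\langle\xi,\varphi\rangle$.

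Fix an invariant open set $O\subset M^\circ$ of full measure such that $O/G$ is a disjoint union of balls with coordinates $h_1=f,h_2,\dots$. Let $\mathcal N$ be the space of invariant $1$-forms $\nu$ with compact support in $O$ and $F(\nu)=0$.

By an \emph{expression} we mean a map of the form
\[
e(A,\nu)=e_1(m,A,\nu)\nabla A+e_0(m,A,\nu)
\]
with values in invariant $1$-forms. Its coefficients are smooth for $|A|\leq\varrho$ and for $\nu$ in the unit ball of a finite-dimensional space. It is \emph{algebraic} if $e_1=0$. It has \emph{size at most $\epsilon$} if $e_1$ and its first derivatives in $(A,\nu)$ are bounded by $\epsilon$, while $e_0$ and its first derivatives in $(A,\nu)$ are bounded by a function of $L^p$ norm at most $\epsilon$.

\begin{lemma}\label{ift}
Let $J$ be regular and $\varrho>0$. There are a finite-dimensional space $\mathcal N_1\subset\mathcal N$ and $\epsilon_1>0$ with the following property. For each expression $e$ of size at most $\epsilon_1$, there are a smooth invariant $A$ with $|A|<\varrho$, an element $\nu$ of the unit ball of $\mathcal N_1$, and a trivial $Y$ with $X_Y$ smooth, such that
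\[
\Gamma(A)+\nu+e(A,\nu)=X_Y^\flat .
\]
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the kernel of $\mathcal D^*$ on invariant forms, and put $\mathcal H_0=\mathcal H\cap\mathcal N^\perp$. On $M^\circ$, an element of $\mathcal H_0$ is dual to $\sum u_iX_{\varphi_i}$ for an invariant function $u$. It satisfies $\int\langle\dot F_J,u\rangle=0$ for each invariant variation of $J$ supported in $M^\circ$.

Use the variations given by Lemma \ref{flux} for $\grad\varphi+tZ$, with $Z\in\mathcal Z$. Lemma \ref{dual}, applied to $\pm u$, gives $u=Y\circ\varphi$ with $\partial Y=0$. For a general variation, \eqref{F} now gives $\int\langle\dot\Phi_J,Y\rangle=0$. Since $J$ is regular, the affine map $Y$ takes values in $\mathcal C^\perp$ on an open set. So $Y$ is trivial.

Choose $\mathcal N_1$ which projects isomorphically onto $\mathcal H\cap\mathcal H_0^\perp$. Then
\[
(\psi,\nu,\eta)\longmapsto\Gamma(\mathcal D^*\psi)+\nu-\eta
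\]
is a smooth map $(W^{2,p}\cap\mathcal H^\perp)\times\mathcal N_1\times\mathcal H_0\to L^p$ between spaces of invariant forms, and its derivative at $0$ is invertible. Since $W^{1,p}\subset C^0$, the map $e(\mathcal D^*\psi,\nu)$ has norm and Lipschitz constant $O(\epsilon_1)$ on a fixed ball. The contraction principle gives a small solution.

For small $\epsilon_1$ the equation is a quasilinear elliptic system in $\psi$. Its coefficients are H\"older continuous, because $\psi\in W^{2,p}$. By Schauder theory $\psi$ is smooth.
\end{proof}

\subsection{The component along $\fa$}

\begin{proposition}\label{first}
If $J$ is regular and \eqref{stable} holds, there is a regular $J'\in AK^G_\omega$ with $F_{J'}=F_J+F(\beta)$.
\end{proposition}

\begin{proof}
Put $\gamma_0=\sum_{\gamma\in\Sigma}\gamma$ and let $\epsilon>0$ be small. Let $\mathcal K$ be the convex set of invariant $1$-forms $\beta'$, with compact support in $M^\circ$, for which
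\[
F(\beta')=-\dv Z+\Psi,\qquad\Psi=\chi\big(\epsilon\gamma_0-(1-\epsilon)\Phi_J\big)+\Psi_+ .
\]
Here $Z\in\mathcal Z$ satisfies $d\varphi(Z)\geq-(1-\epsilon)H_J$. The invariant function $\chi\in C_c^\infty(M^\circ,[0,1])$ is not identically zero. The smooth invariant function $\Psi_+$ takes values in $\mathcal C$ and is supported in $\{\chi>0\}$.

\emph{Step 1: $\beta$ lies in the $L^p$ closure of $\mathcal K$.} Otherwise, by the Hahn--Banach theorem, there is an invariant vector field $X\in L^{p/(p-1)}$ with $\int\beta(X)<\inf_{\mathcal K}\int\beta'(X)$.

The set $\mathcal K$ is stable under adding compactly supported forms with $F=0$, so $X=\sum u_iX_{\varphi_i}$. We can add to $Z$ any element of $\mathcal Z$ with non-negative matrix, so $u=Y\circ\varphi$ with $Y$ monotone, by Lemma \ref{dual}. Since $\Psi_+$ is arbitrary, $Y$ takes values in $\mathcal V$ almost everywhere.

Now take $Z=-(1-\epsilon)\chi'\grad\varphi$, with cut-off functions $\chi'$ increasing to $1$ on $M^\circ$. We find $\int H_J\cdot\partial Y<\infty$. So $Y$ is admissible, by Lemma \ref{integrable}. Letting also $\chi$ increase to $1$ and using Lemma \ref{parts}, we obtain
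\[
\int\langle F_J+F(\beta),Y\rangle<\epsilon\int\langle F_J+\gamma_0,Y\rangle\leq C\epsilon\|Y\| .
\]
The last inequality holds because $F_J+\gamma_0$ is bounded and orthogonal to the trivial fields. This contradicts \eqref{stable} once $C\epsilon\leq\delta_0$. We fix such an $\epsilon$.

\emph{Step 2.} Choose $\varrho$ so that, for $|A|\leq\varrho$, everywhere on $M^\circ$,
\begin{equation}\label{room}
H_{J_A}>(1-\epsilon)H_J,\qquad\Phi_{J_A}-(1-\epsilon)\Phi_J+\epsilon\gamma_0\in\mathcal C^\circ ,
\end{equation}
where $\mathcal C^\circ$ is the relative interior. For the second condition, take the traces of the non-negative form $Q_Y+C|Y|g$ with respect to the two metrics. This gives
\[
\langle\Phi_{J_A},Y\rangle\geq(1-C\varrho)\langle\Phi_J,Y\rangle-C\varrho|Y|\qquad(Y\in\mathcal V).
\]
It suffices to test $Y\in\mathcal V$ in the span of $\mathcal C$, and there $|Y|\leq C\langle\gamma_0,Y\rangle$.

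Take $\epsilon_1$ from Lemma \ref{ift}, and $\beta'\in\mathcal K$ with $\|\beta'-\beta\|_{L^p}<\epsilon_1/2$. By \eqref{room}, $\Phi_{J_A}+\Psi\in\mathcal C^\circ$ on $\{\chi>0\}$. By a partition of unity there are smooth functions $s_\gamma>0$ on $\mathcal C^\circ$ with $\sum_{\gamma\in\Sigma}s_\gamma(c)^2\gamma=c$. Over $O$, choose invariant unit sections $w_\gamma$ of the weight bundles. Replace the coordinate $W$ of $J_A$ by
\[
(1-\chi')W+\chi'\sum_{\gamma\in\Sigma}s_\gamma(\Phi_{J_A}+\Psi)\,w_\gamma ,
\]
where $\chi'$ is an invariant cut-off function supported in $O\cap\{\chi>\epsilon_2\}$. Then apply Lemma \ref{flux} to the resulting structure and the fields $\grad_{J_A}\varphi+Z$.

We obtain $J'_A\in AK^G_\omega$, equal to $J_A$ outside a compact subset of $M^\circ$, with
\[
F_{J'_A}=F_{J_A}+F(\beta')+\big(\Phi_{J'_A}-\Phi_{J_A}-\Psi\big).
\]
Using a fixed invariant metric, write the last term as $F(e'(A))$ with $e'$ algebraic. This term vanishes where $\chi'=1$. It equals $-\Psi$ on $\{\chi\leq\epsilon_2\}$. Elsewhere, it and its derivative in $A$ are bounded independently of $\chi'$.

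Choose $\epsilon_2$ small, and then $\chi'$ equal to $1$ on all of $\{\chi>\epsilon_2\}$ except a set of small measure. Then $e'$ has size less than $\epsilon_1/2$. Moreover $J_A'$ is regular, since $\chi'=1$ somewhere.

Apply Lemma \ref{ift} with $e=e'+\beta'-\beta$. For the resulting $A$ and $Y$,
\[
F_{J'_A}=F_J+F(\beta)+F(X_Y^\flat).
\]
Pair this with $Y$. By Lemma \ref{parts}, and by \eqref{stable} for $\pm Y$, we get $\int|X_Y|^2=0$. So $J'=J'_A$ is as required.
\end{proof}

\subsection{The remaining components}
We call an invariant $1$-form \emph{basic} if $\hat\beta=0$. In what follows, a \emph{family} is a structure $\tilde J\in AK^G_\omega$ whose value at $m$ is a smooth function of $(m,A(m),\nu)$. The new structures come with natural identifications of canonical bundles, and changes of connection are measured through these.

\begin{lemma}\label{spiral}
Let $\tilde J$ be a family, and let $\phi$ be an algebraic expression with values in basic forms and compact support in $O$. There is a family whose connection differs from that of $\tilde J$ by $\phi+e$, with $e$ of arbitrarily small size.
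\end{lemma}

\begin{proof}
Write $\phi=\sum\phi_kdh_k$ and $4\phi_k=(\chi+\phi_k)^2-(\chi-\phi_k)^2$, where $\chi$ is a cut-off function equal to $1$ on the support of $\phi$. Treating the terms one after another, we may assume that $\phi=\mp a^2dh$, with $h$ one of the coordinates.

Since $\dim N=r+\dim M/G\geq3$, the invariant $(1,0)$-forms over $O$ have rank at least two. The components of $O/G$ and the spaces of compatible structures are contractible. So there are orthonormal invariant $(1,0)$-forms $\psi^1=(dh)^{1,0}/|(dh)^{1,0}|$ and $\psi^2$ which depend smoothly and pointwise on $\tilde J$. Keep the orthogonal complement of $\psi^2$, and replace $\psi^2$ by
\[
\psi^2_w=\sqrt{1+|w|^2}\,\psi^2+w\,\bar\psi^2,\qquad w=\lambda^{-1/2}a\,e^{\pm\sqrt{-1}\lambda h}.
\]
This defines an invariant compatible structure, because $\psi^2_w\wedge\bar\psi^2_w=\psi^2\wedge\bar\psi^2$.

Locally, a unit form $\psi^1\wedge\psi^2\wedge\Xi$ is replaced by $\Omega_w=\psi^1\wedge\psi^2_w\wedge\Xi$. In $d\Omega_w$, the derivative of the exponential contributes
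\[
\pm\sqrt{-1}\,\lambda w\,dh\wedge\psi^1\wedge\bar\psi^2\wedge\Xi,\qquad\text{where }\ \bar\psi^2=\sqrt{1+|w|^2}\,\bar\psi^2_w-\bar w\,\psi^2_w .
\]
The form $dh\wedge\psi^1$ has type $(1,1)$. So the $(n,1)$-part of this contribution is $\mp\sqrt{-1}\,a^2dh\wedge\Omega_w$. In \eqref{theta}, all the other terms give the old connection up to an expression of size $O(\lambda^{-1/2})$.
\end{proof}

\begin{proposition}\label{second}
If $J$ is regular and $F(\beta)=0$, then $\rho_J+d\beta$ is the Hermitian Ricci form of an element of $AK^G_\omega$.
\end{proposition}

\begin{proof}
Take $\mathcal N_1$ and $\epsilon_1$ from Lemma \ref{ift} with $\varrho=1$. Cutting off $\beta$, we find $\beta_0\in\mathcal N$ with $\|\beta_0-\beta\|_{L^p}<\epsilon_1/2$.

Along $N^\circ$, the function $\hat\beta_0+\hat\nu$ is fixed by $K$ and orthogonal to $\mathfrak k\oplus\fa$. So it takes values in $\m^K$. Define $w$ with values in $\m^K$ by
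\[
-\tfrac14[\xi,w]=\hat\beta_0+\hat\nu .
\]
We write all $\g$-valued formulas along $N^\circ$ and extend them equivariantly. Put $h=h_2$ and $X=X_f$.

\emph{Step 1: three pointwise operations.} Let $u$ take values in $\m^K$, and let $v$ be the invariant field tangent to $\m$ with $d\mu(v)=u$. Let $\zeta\in\mathrm{span}(df,dh)$, and define $z$ by $\omega(z,\cdot)=-\zeta$. Then $d\mu(z)=0$ and $\omega(z,v)=0$. Both $df$ and $dh$ vanish on $z$ and $v$, since $dh(X_f)=0$.

The map $1+v\otimes\zeta-z\otimes\omega(v,\cdot)$ is symplectic. Conjugating a structure by it adds $g(\zeta,df)u$ to $d\mu(\grad f)$, and $g(\zeta,dh)u$ to $d\mu(\grad h)$. Taking $\zeta$ in the basis $g$-dual to $(df,dh)$, we get two operations:
\begin{itemize}
\item $T^f_u$ adds $u$ to $d\mu(\grad f)$ and preserves $d\mu(\grad h)$;
\item $T^h_u$ adds $u$ to $d\mu(\grad h)$ and preserves $d\mu(\grad f)$.
\end{itemize}

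For an invariant function $b$, let $S_b$ be conjugation by $1+b\,X\otimes df$. It adds to the cometric
\[
b\,(X\otimes\grad f+\grad f\otimes X)+b^2|df|^2X\otimes X .
\]
We have $d\mu(X)=0$, $db(X)=0$ and $\dv X=0$, and $d\mu(\grad f)$ is equivariant. So $S_b$ changes $\Delta\mu$ exactly by
\begin{equation}\label{shear}
-b\,[\xi,d\mu(\grad f)]\in\m^K .
\end{equation}

We also need the full effect of $S_b$ on the connection. The induced map on forms is $\mathcal R=1-b\,df\wedge\iota_X$, and
\[
d\mathcal R\Omega=\mathcal R\,d\Omega-db\wedge df\wedge\iota_X\Omega+b\,df\wedge\mathfrak L_X\Omega .
\]
The $(n-1,1)$-part of $\mathfrak L_X\Omega$ is determined by the Lie derivative of the structure along $X$. This involves no derivatives of the structure, because the structure is invariant and $X$ is tangent to the orbits. By \eqref{theta} and \eqref{ell}, the connection therefore changes by
\begin{equation}\label{shear2}
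-b\,(\theta(X)-\ell(X))\,df=-\tfrac12\,b\,(\Delta f)\,df
\end{equation}
plus terms which involve no derivatives of the structure.

\emph{Step 2: the component along $\m^K$.} Let $\chi\in C_c^\infty(O)$ be invariant and equal to $1$ on the support of $w$, for all $\nu$. For $\delta$ small and $\lambda$ large, put $\tau=\lambda h$ and
\[
b=\delta^{-1}\chi\sin\tau,\qquad w'=\delta^{-1}\chi\cos\tau\,[\xi,d\mu(\grad_{J_A}f)]+\tfrac14\sin2\tau\,[\xi,w].
\]
Consider the families
\[
J_1=T^h_{w'/\lambda}\,T^f_{\delta w\sin\tau}\,J_A,\qquad J_2=S_bJ_1 .
\]
Call an expression \emph{small} if it has size $O(\delta+(\delta\lambda)^{-1})$. For fixed $\tau$, the difference $J_1-J_A$ is of this order in $C^1$ as a function of $(m,A,\nu)$.

In $\Delta\mu=-\dv\grad\mu$, the derivative with respect to $\tau$ contributes $-\lambda\,\partial_\tau d\mu(\grad h)$. For $J_1$ this is $-\partial_\tau w'$. Adding \eqref{shear}, we find that up to a small expression
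\[
\Delta_{J_2}\mu-\Delta_{J_A}\mu=-\partial_\tau w'-b\,[\xi,d\mu(\grad_{J_A}f)+\delta w\sin\tau]=-\tfrac12[\xi,w].
\]

Let $\Theta_i$ be the difference between the connections of $J_i$ and $J$. By \eqref{vert}, the form $\Theta_2-\Gamma(A)-\beta_0-\nu$ is small in the directions of the orbits.

On the other hand, $\Theta_1-\Gamma(A)$ is the sum of an algebraic expression, which comes from the $\tau$-derivative, and a small one. By \eqref{F} and \eqref{shear},
\[
\tfrac12\Delta_{J_1}f=\Theta_1(X)+\tfrac12\langle F_J-\Phi_{J_1},\xi\rangle,\qquad\Theta_1(X)=\Theta_2(X).
\]
So \eqref{shear2} shows that $\Theta_2+b\,\Theta_2(X)\,df-\Gamma(A)$ is also algebraic plus small. Projecting onto basic forms with a fixed metric, we conclude that
\[
\Theta_2+b\,\Theta_2(X)\,df=\Gamma(A)+\beta_0+\nu-\phi+e',
\]
where $e'$ is small and $\phi$ is algebraic, basic and compactly supported in $O$. Fix $\delta$ and then $\lambda$ so that $e'$ has size less than $\epsilon_1/4$.

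\emph{Step 3.} Apply Lemma \ref{spiral} to $J_2$ and $\phi$. As $b$ is now fixed, we get a family $J_3$ with $\rho_{J_3}=\rho_J+d\Theta$ and
\[
\Theta+b\,\Theta(X)\,df=\Gamma(A)+\beta_0+\nu+e'',
\]
where $e''$ has size less than $\epsilon_1/2$. Lemma \ref{ift}, with $e=e''+\beta_0-\beta$, gives a smooth $A$, an element $\nu$ and a trivial $Y$ for which
\[
\Theta+b\,\Theta(X)\,df=\beta+X_Y^\flat .
\]
Since $F(df)=F(\beta)=0$, this gives $F_{J_3}-F_J=F(X_Y^\flat)$. Pairing with $Y$, we get $X_Y=0$ by Lemma \ref{parts}. Then $\Theta(X)=\beta(X)=0$, and so $\Theta=\beta$.
\end{proof}

\section{Proof of Theorem \ref{main}}

For $J\in AK^G_\omega$, write $\omega=\rho_J+d\beta$ with $\beta$ invariant. By \eqref{norm} and \eqref{F},
\begin{equation}\label{fano}
F_J+F(\beta)=2\,\pi(\varphi-\kappa).
\end{equation}
Clearly (i) implies (ii).

Suppose that $s_J$ is constant, so that $d\beta\wedge\omega^{n-1}=0$. Regard $Y\in\mathcal V$ as a constant field. Then $X_Y$ is the Hamiltonian field of the Lipschitz function $\langle Y,\varphi\rangle$, so $\int\beta(X_Y)=0$ by Stokes' theorem. By \eqref{fano} and Lemma \ref{parts},
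\[
2\,\mathrm{Vol}(M)\,\langle\bary-\kappa,Y\rangle=\int\langle F_J,Y\rangle=\int\langle\Phi_J,Y\rangle\geq0 .
\]
If equality holds, then $J$ minimizes the non-negative functional $J'\mapsto\int\langle F_{J'},Y\rangle$ on $AK^G_\omega$. Hence $\mathcal D^*X_Y^\flat=0$ weakly. By elliptic regularity $X_Y$ is smooth, and so is $\langle Y,\varphi\rangle$. Thus (ii) implies (iii).

Now assume (iii), and put $c=\pi(\bary-\kappa)$. Then $c\in\mathcal C$. We first reduce to the case $c\in\mathcal C^\circ$.

The face $\mathcal V\cap c^\perp$ of the rational polyhedral cone $\mathcal V$ spans the Lie algebra $\fa_1$ of a subtorus $\mathbb A_1\subset\mathbb A$. The functions $\langle Y,\varphi\rangle$, for $Y\in\fa_1$, are smooth. On $M^\circ$ their flows generate the action $a\cdot(gm)=g\,a\,m$, where $m\in N^\circ$. By density they generate a Hamiltonian action of $\mathbb A_1$ on $M$ which commutes with $G$.

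Replace $G$ by $G\times\mathbb A_1$, and take $J$ and $\beta$ invariant under this group. This does not change $N$, the torus $\mathbb A$, the principal orbits, or the functions $F_J=\Delta_J\varphi+\Phi_J$ and $F(\beta)$. It replaces $\Sigma$ by $\Sigma\cap\fa_1^\perp$. So it replaces $\mathcal C$ by the face which contains $c$ in its relative interior.

We may therefore suppose that $c\in\mathcal C^\circ$. Then $\mathrm{dist}(Y,\mathcal C^\perp)\leq C\langle c,Y\rangle$ on $\mathcal V$. For an admissible field $Y$, \eqref{fano} gives
\[
\tfrac12\int\langle F_J+F(\beta),Y\rangle=\int\langle\varphi-\bary,Y\rangle+\int\langle c,Y\rangle .
\]
Both terms on the right are non-negative. By Lemma \ref{korn}, the first controls the $L^1$ distance from $Y$ to a field $Y_0$ with $\partial Y_0=0$. The sum therefore controls $\int\mathrm{dist}(Y_0,\mathcal C^\perp)$. This is a norm on the finite-dimensional space of such fields modulo the trivial ones. So \eqref{stable} holds, and Theorem \ref{calabi} gives $J'\in AK^G_\omega$ with $\rho_{J'}=\omega$. \qed

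\begin{example}
Let $M$ be the toric Fano manifold $\mathbb P(\mathcal O\oplus\mathcal O(1,-1,-1))\to(\mathbb{CP}^1)^3$, with a monotone form invariant under $SU(2)^3\times S^1$. The circle has moment map $x\in[-1,1]$. Its reduced spaces are products of spheres with areas $2\pi(2+x)$, $2\pi(2-x)$ and $2\pi(2-x)$. The mean value of $x$ on $M$ is thus
\[
\int_{-1}^1x(2+x)(2-x)^2dx\Big/\int_{-1}^1(2+x)(2-x)^2dx=-\frac{17}{110}.
\]
Each factor $SU(2)$ acts with trivial principal isotropy, and its Futaki invariant vanishes because the group is semisimple. Normalize the positive root to be $2$. Then $\kappa=2$ and $\mathcal C=\mathcal V=[0,\infty)$.

For the first factor $\varphi=2+x$, so $\bary<\kappa$. No metric of constant Hermitian scalar curvature is invariant under this factor, although there is a HEAK metric invariant under its maximal torus. For the second factor $\varphi=2-x$, so $\bary>\kappa$, and there is an invariant HEAK metric. There is no toric one, because the mean value of $x$ is not zero.
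\end{example}

\begin{remark}
If $P$ is a point, then $M$ is the product of a coadjoint orbit and a manifold on which $G$ acts trivially. The hypothesis $\dim M/G\geq2$ is used only in Lemma \ref{spiral} and Proposition \ref{second}. In particular, (iii) remains necessary in cohomogeneity one, where we do not claim the converse. Note also that our construction changes $J$ by more than a diffeomorphism. It does not decide whether a given almost-complex structure is compatible with a HEAK metric.
\end{remark}

\end{document}
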